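\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\step}[2]{\par\medskip\noindent Step #1: #2.\par\nopagebreak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\e}{\epsilon}
\newcommand{\dimh}{\dim_{\mathrm H}}
\newcommand{\dimp}{\dim_{\mathrm P}}
\newcommand{\ubd}{\overline{\dim}_{\mathrm B}}
\newcommand{\lbd}{\underline{\dim}_{\mathrm B}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}
\title[Nearly optimal expander and sum-product estimates]{Nearly optimal expander and sum-product estimates for sets of small dimension}
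\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every real analytic function $f(x,y)$ which is not of special form is a nearly perfect expander for Borel sets of small dimension: the packing dimension of $f(A\times B)$ is at least $(1-o(1))(\dimh A+\dimh B)$. In the same regime we obtain the sum-product exponent $3/2-o(1)$. No regularity is assumed of the sets. We also show that the first statement fails for the Hausdorff dimension of the image.
\end{abstract}
\maketitle

\section{Introduction}
We describe in turn an expander estimate, a sum-product estimate, and the projection theorem which implies both.

\subsection{Expander results}
Let $f$ be real analytic on a connected open neighbourhood of $[0,1]^2$. We call $f$ \emph{special} if it agrees on some open set with $h(p(x)+q(y))$, where $h,p,q$ are analytic. Special functions, such as $x+y$ and $xy$, need not expand dimension. Raz and Zahl \cite{RZ} proved that all other functions do. The best explicit bound for sets of small dimension is the following. It is due to Demeter and O'Regan \cite{DO} for $f(x,y)=x(x+y)$, and to Li, Pham, Pham and Shen \cite{LPPS} in general.

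\begin{theorem}[\cite{DO,LPPS}]\label{thm.known}
If $f$ is not special and $A,B\subset[0,1]$ are Borel sets of Hausdorff dimension $s\in(0,2/3]$, then $\dimh f(A\times B)\ge 4s/3$.
\end{theorem}

Demeter and O'Regan ask for the correct exponent. They name $3/2$ as a target, and suggest that in some range of dimensions $f(A\times B)$ might be as large as $A\times B$. Our main result confirms this asymptotically, when the image is measured by packing dimension.

\begin{theorem}\label{thm.main}
For every $\e>0$ there is $s_0>0$ with the following property. If $f$ is not special and $A,B\subset[0,1]$ are Borel sets with $0<\dimh A,\dimh B\le s_0$, then
\[
\dimp f(A\times B)\ge(1-\e)(\dimh A+\dimh B).
\]
\end{theorem}

Thus the exponent $4/3$ becomes $2-o(1)$, and $2$ is best possible. The threshold $s_0$ does not depend on $f$. If the box dimensions of the sets are comparable to their Hausdorff dimensions, the expansion occurs at every small scale.

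\begin{theorem}\label{thm.all}
For all $\e>0$ and $K\ge1$ there is $\sigma_0>0$ with the following property. Let $0<\sigma\le\sigma_0$, and let $A,B\subset[0,1]$ be compact sets whose Hausdorff and upper box dimensions all lie in $[\sigma/K,\sigma]$. If $f$ is not special, then
\[
\lbd f(A\times B)\ge(1-\e)(\dimh A+\dimh B).
\]
\end{theorem}

For finite sets the problem goes back to Elekes and R\'onyai \cite{ER}. Raz, Sharir and Solymosi \cite{RSS} obtained the exponent $4/3$, and Solymosi and Zahl \cite{SZ} raised it to $3/2$. Elekes conjectured the exponent $2-o(1)$, but Pohoata \cite{Po} recently disproved this with the nonspecial polynomial $x+y+(x-y)^2$. We adapt his construction to fractal sets.

\begin{theorem}\label{thm.ex}
Let $f(x,y)=x+y+(x-y)^2$. There is $c>0$ such that for each $s\in(0,1)$ there is a compact set $A\subset[0,1]$ with $\dimh A=s$ and
\[
\dimh f(A\times A)\le\lbd f(A\times A)\le(2-c)s.
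\]
\end{theorem}

So packing dimension cannot be replaced by Hausdorff dimension in Theorem \ref{thm.main}, and the box dimension hypothesis cannot be dropped from Theorem \ref{thm.all}. We do not improve the Hausdorff dimension bound in Theorem \ref{thm.known}, and our method gives no useful value of $s_0$.

Theorem \ref{thm.known} is proved by counting solutions of $f(a,b)=f(a',b')$ with an incidence estimate. We use no incidence theorem. We linearise $f$ at $k$ points $(x_1,y),\dots,(x_k,y)$ and use a Pl\"unnecke-type inequality to eliminate the piece of $B$ near $y$. What remains is a projection of a set in $\R^k$ which does not depend on $y$. The elimination costs a proportion $1/k$ of the dimension of $B$, and we take $k$ large.

\subsection{A sum-product estimate}
The case $k=2$ of the same argument gives the following.

\begin{theorem}\label{thm.sp}
For every $\e>0$ there is $s_0>0$ such that every Borel set $A\subset\R$ with $0<\dimh A\le s_0$ satisfies
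\[
\dimp(A+A)+\dimp(AA)\ge(3-\e)\dimh A.
\]
\end{theorem}

In particular, one of $A+A$ and $AA$ has packing dimension, and hence upper box dimension, at least $(3/2-o(1))\dimh A$. The constant $3$ is optimal, as is seen from the numbers with digits in $\{0,\dots,q-1\}$ in a base much larger than the large integer $q$.

After Bourgain's theorem \cite{Bo}, the best exponents for general sets were $5/4$, due to Ren and Wang \cite{RW}, and $29/23$ for box dimensions, due to Cushman and O'Regan \cite{CO}. Orponen and Shmerkin \cite{OS} reached $3/2$ for Ahlfors regular sets of dimension at most $1/2$, and Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} extended this to a class of spread-out sets. For finite sets the best published exponent is slightly above $4/3$; see the discussion in \cite{OS}.

\subsection{A projection estimate}
Our main tool says that a sparse random vector is almost determined by its projection in a typical direction. The notation is explained in the next subsection.

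\begin{theorem}\label{thm.proj}
For all $k\ge2$, $K\ge1$ and $\eta\in(0,1)$ there is $\lambda_0>0$ such that the following holds for $0<\lambda\le\lambda_0$, $C_0\ge1$ and $n\ge n_0(k,K,\eta,\lambda,C_0)$.

Let $J$ be a compact interval and let $\gamma:J\to\R^k$ satisfy $\|\gamma\|_{C^k}\le C_0$ and $|\det(\gamma,\gamma',\dots,\gamma^{(k-1)})|\ge C_0^{-1}$. Let $\nu$ be a probability measure on $J$ with
\begin{equation}\label{eq.nu}
\nu(B(y,2^{-r}))\le C_02^{-\lambda r/K},\qquad|\spt\nu|_r\le C_02^{\lambda r}\qquad(y\in J,\ r\ge0).
\end{equation}
If the random vector $U$ takes values in a set $E\subset[0,1)^k$ with $|E|_n\le2^{\lambda n}$, then
\[
\int H\big([U]_{(1-\eta)n}\,\big|\,[\langle U,\gamma(y)\rangle]_n\big)\,d\nu(y)\le\eta\lambda n.
\]
\end{theorem}

The examples of Kaufman and Mattila \cite{KM} show that the first condition in \eqref{eq.nu} does not suffice. The closest earlier results are the Marstrand-type theorems of \cite{OS,CSWZ}. These have no loss, and they hold for all dimensions, but they require $\nu$ to be locally unconcentrated at most points and scales. Our condition is global, and it allows $\nu$ to look like a point mass at the great majority of scales. This matters because an upper bound for $\ubd f(A\times B)$ provides \eqref{eq.nu} for free.

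One part of the proof compares nearby directions, finds a product structure in thin slabs, and applies an inverse theorem for convolutions. This idea comes from Orponen \cite{Or}, Wu \cite{Wu} and Orponen--Shmerkin \cite{OS}. For us it yields no contradiction by itself. It shows that a certain \emph{set of scales} has small doubling. Freiman's theorem then produces long gaps in this set, and directions at intermediate distances fill the gaps with more entropy than $U$ possesses.

\subsection{Definitions and notation}
We write $\dimh,\dimp,\lbd,\ubd$ for Hausdorff, packing, lower box and upper box dimension. A probability measure $\mu$ is \emph{$s$-Frostman} if $\mu(B(x,\delta))=O(\delta^s)$. Logarithms are to base $2$.

For $r\in\R$, a cube of \emph{level} $r$ is a half-open dyadic cube of side $2^{-\lfloor r\rfloor}$. We write $[x]_r$ for the cube of level $r$ containing $x$, and $|E|_r$ for the number of such cubes meeting $E$. We use $\#$ for cardinality and $H$ for Shannon entropy, and put $H_r(X)=H([X]_r)$. We write $H_r(\alpha)$ for this quantity when $X$ has law $\alpha$. Finite-valued random variables are identified with the partitions they generate.

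Two facts are used without comment. If $X$ varies by $O(2^{-r})$ on each atom of a partition $\cG$, then $H([X]_r|\cG)=O(1)$. Also, $H_r(X)$ changes by $O(1)$ if $X$ is translated, perturbed by $O(2^{-r})$, or multiplied by a number of size comparable to $1$.

\section{Auxiliary results}

Let $V,X_1,\dots,X_k$ be independent bounded real random variables. The Kaimanovich--Vershik inequality \cite{KV}, applied after rounding, bounds $H_r(V+\sum X_i)-H_r(V)$ by $\sum(H_r(V+X_i)-H_r(V))+O_k(1)$. Since $H_r(\sum X_i)\le H_r(V+\sum X_i)+O(1)$, this gives
\begin{equation}\label{eq.kv}
\sum_{i=1}^kH_r(V+X_i)\ge(k-1)H_r(V)+H_r\Big(\sum_{i=1}^kX_i\Big)-O_k(1).
\end{equation}

The next statement is Hochman's inverse theorem \cite[Theorem 2.7]{Ho}, after rescaling and averaging over components.

\begin{theorem}[Hochman]\label{thm.hoch}
For all integers $q\ge1$ and all $\e>0$ there is $\delta>0$ such that the following holds for $C\ge1$ and $L\ge L_0(q,\e,C)$. Let $r_0\in\Z$, and let $\alpha,\beta$ be probability measures supported on intervals of length $C2^{-r_0}$, with
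\[
H_{r_0+L}(\alpha*\beta)\le H_{r_0+L}(\alpha)+\delta L.
\]
Then all but at most $\e L$ integers $r\in[r_0,r_0+L)$ satisfy
\[
H_{r+q}(\alpha)-H_r(\alpha)\ge q-\e\quad\text{or}\quad H_{r+q}(\beta)-H_r(\beta)\le\e.
\]
\end{theorem}

We use the Balog--Szemer\'edi--Gowers theorem in the following form, which combines \cite[Theorem 2.29]{TV} with Ruzsa's triangle inequality.

\begin{lemma}\label{lem.bsg}
Let $S,R,F\subset\Z$ have at most $CN$ elements each, and suppose that at least $N^2/C$ pairs $(t,\rho)\in S\times R$ satisfy $t+\rho\in F$. Then some $S'\subset S$ has $\#S'\ge N/C'$ and $\#(S'-S')\le C'\#S'$, where $C'$ depends only on $C$.
\end{lemma}

The following lemma says that a set with small doubling can increase its density only by splitting into well separated clusters.

\begin{lemma}\label{lem.gap}
For all $C\ge1$ and $T\ge4$ there is $M_1$ with the following property. Let $n\ge1$ and let $S\subset[0,n]\cap\Z$ be nonempty, with $\#(S-S)\le C\#S$. Then there is $G\in(0,n]$ such that
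\begin{enumerate}
\item[(a)] no distance between points of $S$ lies in $(G/T,G]$;
\item[(b)] an interval of length $\ell\ge G/T$ contains at most $M_1\ell\,\#S/n$ points of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Freiman's theorem \cite[Chapter 5]{TV} there are $d=O_C(1)$, a symmetric box $P\subset\R^d$ containing $O_C(\#S)$ lattice points, and a linear form $\phi$ with integer coefficients, such that $S-S\subset\phi(P\cap\Z^d)$. Put
\[
r_i=nT^{-i},\qquad Q_i=\{x\in P\cap\Z^d:|\phi(x)|\le r_i\},\qquad q_i=\#Q_i/r_i.
\]
Let $i_*\ge0$ be least with $Q_{i_*}=Q_{i_*+1}$, and let $G=r_{i_*}$. Then (a) holds.

Suppose that $i<i'\le i_*$ and that $Q_i$ and $Q_{i'}$ span the same space $V$. Write $P_i=P\cap V\cap\{|\phi|\le r_i\}$, and likewise $P_{i'}$. There is $x\in Q_i$ with $|\phi(x)|>r_i/T$. The sets $\frac12P_{i'}+\frac u2x$, $0\le u\le1$, lie in $P_i$, and at least $r_i/(2Tr_{i'})$ of them have disjoint interiors. Hence
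\[
\operatorname{vol}P_i\ge\frac{r_i}{2^{d+1}Tr_{i'}}\operatorname{vol}P_{i'}.
\]
If the lattice points in a symmetric convex body span the ambient space, their number is comparable to the volume divided by the covolume, with constants depending only on the dimension \cite[Section 3.5]{TV}. So $q_{i'}=O_d(Tq_i)$.

The span of $Q_i$ changes at most $d$ times, and always $q_{i+1}\le Tq_i$. Therefore $q_i=O_{C,T}(\#S/n)$ for all $i\le i_*$. If $G/T\le\ell\le n$, choose $i\le i_*$ with $\ell\le r_i\le T\ell$. An interval of length $\ell$ contains at most $\#Q_i$ points of $S$, which gives (b). For $\ell>n$, (b) is trivial.
\end{proof}

The \emph{rank} of a function $g(x,y)$ is the dimension of the span of the functions $g(x,\cdot)$. It equals the dimension of the span of the functions $g(\cdot,y)$.

\begin{lemma}\label{lem.rank}
Suppose that $f$ is not special and that $f_xf_y\ne0$ on an open rectangle $I\times J$. Then $f_x/f_y$ or $f_y/f_x$ has infinite rank on $I\times J$.
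\end{lemma}

\begin{proof}
Let $g=f_x/f_y$, and suppose that $g$ and $1/g$ have finite rank. The functions $g(x,\cdot)^{\pm1}$, $x\in I$, then generate a finitely generated $\mathbb C$-algebra $\mathcal A$ of analytic functions on $J$. This is an integral domain, so by Rosenlicht's unit theorem \cite{Ro} the group $\mathcal A^\times/\mathbb C^\times$ is finitely generated. Thus uncountably many of the functions $g(x,\cdot)$ are proportional to one another. By analyticity $g_y/g$ does not depend on $x$, so $g=p'(x)/q'(y)$ for some analytic $p,q$. Then $f$ is locally a function of $p(x)+q(y)$, a contradiction.
\end{proof}

\section{Proofs of expander and sum-product results}

Theorems \ref{thm.main}, \ref{thm.all} and \ref{thm.sp} follow from one more general statement, which we deduce from Theorem \ref{thm.proj} in Section \ref{sect.star}.

\begin{proposition}\label{prop.star}
For all $k\ge2$, $K\ge1$ and $\e>0$ there is $\sigma_0>0$ such that the following holds for $0<\sigma\le\sigma_0$. Let $I_1,\dots,I_k,J$ be compact intervals. Let $f_i$ be smooth near $I_i\times J$, with nowhere vanishing first partial derivatives, and put $g_i=\partial_xf_i/\partial_yf_i$. Assume that
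\begin{equation}\label{eq.wr}
\det\big(\partial_y^jg_i(x_i,y)\big)_{1\le i\le k,\ 0\le j<k}\ne0\quad\text{on }I_1\times\dots\times I_k\times J.
\end{equation}
Let $A_i\subset I_i$ and $B\subset J$ be the supports of an $s_i$-Frostman measure $\mu_i$ and a $t$-Frostman measure $\nu$. Assume that these sets have upper box dimension at most $\sigma$, and that $t\ge\sigma/K$. Then
\[
\liminf_{n\to\infty}\frac1n\sum_{i=1}^k\log|f_i(A_i\times B)|_n\ge\sum_{i=1}^ks_i+(k-1)t-\e\sigma.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm.all} assuming Proposition \ref{prop.star}]
Take an $s$-Frostman measure on $A$ and a $t$-Frostman measure on $B$, where $s,t\ge\sigma/(2K)$ are close to the Hausdorff dimensions. Their supports $A_0,B_0$ have no isolated points. A nonzero analytic function cannot vanish identically on a product of such sets, by the one-variable uniqueness theorem. So there is an open rectangle $I\times J$ which meets $A_0\times B_0$ and on which $f_xf_y\neq0$.

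By Lemma \ref{lem.rank}, after possibly exchanging the variables, $g=f_x/f_y$ has infinite rank there. Linearly independent analytic functions have nonzero Wronskian. So for each $k$ the determinant \eqref{eq.wr}, with all $g_i=g$, is not identically zero on $I^k\times J$. It is therefore nonzero at some point of $(A_0\cap I)^k\times(B_0\cap J)$. Restrict the measures to small intervals centred at the coordinates of this point, and normalise. Proposition \ref{prop.star}, with $2K$ and $\e'$ in place of $K$ and $\e$, gives
\[
k\,\lbd f(A\times B)\ge ks+(k-1)t-\e'\sigma.
\]
Since $\sigma\le K\dimh A$, it suffices to take $k$ large and $\e'$ small in terms of $K$ and $\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Let $\sigma=\dimh A+\dimh B$, and suppose that $\dimp f(A\times B)<(1-\e)\sigma$. Take compact sets $A_0\subset A$ and $B_0\subset B$ which are the supports of $s$- and $t$-Frostman measures, with $s,t>0$ and $s+t\ge(1-\e/2)\sigma$. The image is covered by countably many closed sets of upper box dimension less than $(1-\e)\sigma$. By Baire's theorem, after restricting the measures to intervals, we may assume that
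\[
\ubd f(A_0\times B_0)<(1-\e)\sigma.
\]
Restricting further, we may assume that $f_xf_y\ne0$ on a rectangle containing $A_0\times B_0$. Then the image contains bi-Lipschitz copies of $A_0$ and $B_0$, so both have upper box dimension less than $(1-\e)\sigma$. In particular $\min(s,t)\ge\e\sigma/2$. Theorem \ref{thm.all}, with $K=2/\e$ and with $\e/2$ in place of $\e$, gives $\lbd f(A_0\times B_0)\ge(1-\e/2)^2\sigma$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sp}]
Let $s=\dimh A$ and $\e<1$. Suppose that $\dimp(A+A)<D_1$ and $\dimp(AA)<D_2$, where $D_1+D_2=(3-\e)s$. Let $A_0\subset A\setminus\{0\}$ be the compact support of a $(1-\e/6)s$-Frostman measure. Baire's theorem in $A_0^3$ gives the supports $A_1,A_2,B$ of three restrictions of this measure to intervals, with
\[
\ubd(A_1+B)<D_1,\qquad\ubd(A_2B)<D_2.
\]
All three sets have upper box dimension at most $\sigma=3s$. For $f_1=x+y$ and $f_2=xy$ we have $g_1=1$ and $g_2=y/x$, so \eqref{eq.wr} holds. Proposition \ref{prop.star}, with $k=2$, $K=6$ and $\e/12$ in place of $\e$, gives $D_1+D_2\ge(3-3\e/4)s$. This is a contradiction.
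\end{proof}

\subsection{Proof of Proposition \ref{prop.star}}\label{sect.star}
\begin{proof}
Let $X_1,\dots,X_k,Y$ be independent, with laws $\mu_1,\dots,\mu_k,\nu$. Put $Z_i=f_i(X_i,Y)$ and
\[
a(r)=\sum_iH_r(X_i),\qquad b(r)=H_r(Y),\qquad z(r)=\sum_iH_r(Z_i).
\]
Let $\eta$ be small in terms of $k$ and $\e$, and let $\lambda=3k\sigma$. Choose $\sigma_0$ so that $\lambda\le\lambda_0(k,3kK,\eta)$. Implicit constants may depend on the functions and measures. The linearisation below is that of the local entropy method of Hochman and Shmerkin \cite{HS}.

\step{1}{Passing from level $r$ to level $2r$}
We claim that for large $r$,
\begin{equation}\label{eq.double}
z(2r)-z(r)\ge a((2-\eta)r)-a(r)+(k-1)(b(2r)-b(r))-\eta\lambda r-O(1).
\end{equation}
We may take $r$ to be an integer. Condition on the intervals $[X_1]_r,\dots,[X_k]_r,[Y]_r$, and let $x_i\in A_i$ and $y\in B$ be the least points in these intervals. The variables $U_i=2^r(X_i-x_i)$ and $V=2^r(Y-y)$ are independent and lie in $[0,1)$. By Taylor's formula, the conditional entropy of $[Z_i]_{2r}$ is
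\[
H_r\big(V+g_i(x_i,y)U_i\big)+O(1).
\]
The conditioning determines $Z_i$ to within $O(2^{-r})$, so the average of this entropy is at most $H_{2r}(Z_i)-H_r(Z_i)+O(1)$.

Write $U=(U_1,\dots,U_k)$ and $\gamma(y)=(g_i(x_i,y))_{i\le k}$. By \eqref{eq.kv},
\begin{equation}\label{eq.star}
\sum_iH_r\big(V+g_i(x_i,y)U_i\big)\ge(k-1)H_r(V)+H_r(\langle U,\gamma(y)\rangle)-O(1).
\end{equation}
Keep the intervals $[X_i]_r$ fixed and average over $[Y]_r$. The law of $U$ does not change, and moving $y$ within its interval changes the last entropy by $O(1)$. So its average is $\int H_r(\langle U,\gamma(y)\rangle)\,d\nu(y)+O(1)$.

For large $r$, the vector $U$ takes values in at most $\prod_i2|A_i|_{2r}\le2^{\lambda r}$ cubes of level $r$. The hypotheses of Theorem \ref{thm.proj} on $\gamma$ and $\nu$ hold with $3kK$ in place of $K$, and with $C_0$ independent of $x_1,\dots,x_k$. Hence
\[
\int H_r(\langle U,\gamma(y)\rangle)\,d\nu(y)\ge H_{(1-\eta)r}(U)-\eta\lambda r.
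\]
Averaging \eqref{eq.star} over the intervals $[X_i]_r$ as well gives \eqref{eq.double}.

\step{2}{Summing over scales}
Adding \eqref{eq.double} for $r=u/2,u/4,\dots$ gives, for large real $u$,
\[
z(u)\ge a(u)+(k-1)b(u)-\eta\lambda u-O(\log u)-\sum_{l\ge0}\big[a(2^{-l}u)-a(2^{-l}(1-\eta/2)u)\big].
\]
Here only the terms with $2^l\le u$ can be nonzero. Average over $u\in[(1-\sqrt\eta)n,n]$. Since $a$ is nondecreasing, the average of the $l$th bracket is at most $\sqrt\eta\,a(2^{-l}n)$. Also $a(r)\le2k\sigma r+O(1)$, so these averages sum to at most $4k\sqrt\eta\,\sigma n+O(\log n)$. The Frostman conditions give $a(u)\ge u\sum s_i-O(1)$ and $b(u)\ge tu-O(1)$. As $z$ is nondecreasing and $s_i,t\le\sigma$, we obtain
\[
z(n)\ge\Big(\sum_is_i+(k-1)t-9k\sqrt\eta\,\sigma\Big)n-O(\log n).
\]
Finally, $H_n(Z_i)\le\log|f_i(A_i\times B)|_n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.ex}}
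\begin{proof}
The polynomial and the congruence argument in Step 2 are Pohoata's \cite{Po}. We need in addition that the sets are well distributed in $[0,1]$.

By a theorem of Hajir, Maire and Ramakrishna (see \cite[Proposition 4]{LPZ}), there are $\Delta\ge1$ and totally real fields $\mathbb F$ of arbitrarily large degree $d$ and discriminant at most $\Delta^d$, together with infinitely many odd primes which split completely in all of them. Let $Q$ be a product of $l$ of these primes, where $\vartheta=(2/3)^l$ satisfies $92\vartheta\Delta^2\le1/2$. Put $X=\max(Q,4\Delta)$ and $N=(X/2\Delta)^d$. Let $\mathcal O$ be the ring of integers of $\mathbb F$, and let $\iota_1,\dots,\iota_d$ be the real embeddings. Define
\[
\mathcal A=\Big\{a\in\mathcal O:0\le\iota_1(a)\le Q,\ \sum_{i\ge2}\iota_i(a)^2\le dX^2\Big\},\qquad E=\iota_1(\mathcal A)/Q.
\]

\step{1}{$E$ meets every subinterval of $[0,1]$ of length $1/N$}
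Let $\varrho=\Delta^dX^{1-d}$, and consider the lattice of points
\[
(\iota_1(a)/\varrho,\ \iota_2(a)/X,\dots,\iota_d(a)/X),\qquad a\in\mathcal O.
\]
Its dual is the inverse different, embedded with the reciprocal scalings. The coordinates of a nonzero dual vector thus have product at least $\varrho X^{d-1}\Delta^{-d}=1$ in absolute value, so its length is at least $\sqrt d$. By Banaszczyk's transference theorem \cite{Ba}, the covering radius of a lattice times the minimal length in its dual is at most $d$. So our lattice has covering radius at most $\sqrt d$. Applying this to points on the first axis, we see that $E$ meets every subinterval of $[0,1]$ of length $2\varrho\sqrt d/Q$. This is less than $1/N$ for large $d$.

\step{2}{The image of $E\times E$}
For $a,b\in\mathcal A$ we have
\[
Q^2f(\iota_1(a)/Q,\iota_1(b)/Q)=\iota_1(v),\qquad v=Q(a+b)+(a-b)^2,
\]
and $\sum_i|\iota_i(v)|\le11dX^2$. The element $v$ is a square modulo $Q$. Since the primes split completely, it lies in one of at most $(\vartheta Q)^d$ residue classes. Distinct elements of one class are at $\ell^1$ distance at least $Qd$, by the AM--GM inequality. Comparing volumes of $\ell^1$ balls, each class contains at most $(23X^2/Q)^d$ values of $v$. Hence
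\[
\#f(E\times E)\le(23\vartheta X^2)^d\le2^{-d}N^2=N^{2-c},\qquad c=1/\log(X/2\Delta).
\]

\step{3}{The Cantor set}
Choose a point $e\in E$ from every second interval of length $1/N$, and form the intervals $[e,e+N^{-1/s}]$. Do this for a rapidly increasing sequence $N_1,N_2,\dots$ of admissible values. At each stage keep only the intervals contained in an interval of the previous stage, starting from $[0,1]$, and let $A$ be the limit set. The standard estimate for such sets \cite[Example 4.6]{Fa} gives $\dimh A=s$. For each $i$, the set $f(A\times A)$ is covered by $N_i^{2-c}$ intervals of length $O(N_i^{-1/s})$.
\end{proof}

\section{Proof of Theorem \ref{thm.proj}}

For $y\in J$ write
\[
p_i=p_i(y)=\langle U,\gamma^{(i)}(y)\rangle,\qquad[p_{\le j}]_r=([p_0]_r,\dots,[p_j]_r),
\]
and define $[p_{<j}]_r$ similarly. Theorem \ref{thm.proj} is the case $j=0$ of the following.

\begin{proposition}\label{prop.jet}
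For $0\le j\le k-1$, Theorem \ref{thm.proj} holds with its conclusion replaced by
\[
\int H\big([U]_{(1-\eta)n}\,\big|\,[p_{\le j}]_n\big)\,d\nu(y)\le\eta\lambda n.
\]
\end{proposition}

\begin{proof}
We use downward induction on $j$. For $j=k-1$ the left side is $O(1)$. Let $1\le j\le k-1$ and assume the statement for $j$. Suppose that
\begin{equation}\label{eq.contra}
\int H\big([U]_{(1-\eta)n}\,\big|\,[p_{<j}]_n\big)\,d\nu>\eta\lambda n.
\end{equation}

The letters $c,C,c_1,c_2$ denote positive constants depending only on $k,K,\eta$, and never on the parameters we now introduce. We first choose a large integer $T$, and then a large integer $M$, both in terms of $k,K,\eta$. Put
\[
\Lambda=M\lambda,\qquad\theta=1/\lceil24M/\eta\rceil.
\]
The measure $\nu$ satisfies \eqref{eq.nu} with $(\Lambda,MK)$ in place of $(\lambda,K)$. We take $\lambda_0$ so small that the induction hypothesis applies with $(\Lambda,MK,\theta^2)$ in place of $(\lambda,K,\eta)$, and that $2\Lambda$ is less than the constant $c_1$ of Step 7.

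Finally we choose, in this order, a large multiple $m$ of $\theta^{-2}$, a large multiple $L$ of $m$, and $n_0$. Constants in $O(\cdot)$ may depend on $k,K,\eta,\lambda,C_0$, but not on $m,L,n$. Multiples of $m$ are called \emph{grid points}, and $\E$ denotes expectation with respect to $U$.

\step{1}{Regularising $U$}
Define
\[
\cE=\sum_{r\in m\Z\cap[m,n]}H\big([U]_r\,\big|\,[U]_{r-\theta m}\big).
\]
Replace $U$ by $2^{-\phi}U$ and $n$ by the largest grid point not exceeding $n+\phi$, where $0\le\phi<m$. Averaging over $\phi$, we can arrange that $\cE\le\theta\lambda n+O(m)$. This costs $O(m)$ in \eqref{eq.contra} and in the bound for $\log|E|_n$.

For a cube $Q$ of level $n$ meeting $E$, let $N_r(Q)$ be the number of such cubes in its ancestor of level $r$. The \emph{type} of $Q$ is the sequence of nonnegative integers $\ell_r=\lceil\log(N_r(Q)/N_{r+m}(Q))\rceil$, indexed by the grid points $r\in[0,n)$. Their sum is at most $\log|E|_n+n/m\le2\lambda n$, so there are $2^{O(n\log m/m)}$ types. Conditioning on the type of $[U]_n$ lowers the left side of \eqref{eq.contra} by $O(n\log m/m)$ at most, and does not increase $\cE$, on average. After conditioning on a suitable type we thus have
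\begin{equation}\label{eq.start}
\int H\big([U]_{(1-\eta)n}\,\big|\,[p_{<j}]_n\big)\,d\nu\ge\cE+\tfrac34\eta\lambda n.
\end{equation}
Put $h(r)=\sum_{r'<r}\ell_{r'}$, so that $h(n)\le2\lambda n$. A cube of level $r+m$ which contains a cube of our type holds at least a proportion $2^{-\ell_r}$ of the cubes counted in its parent. So for grid points $a\le b$, given $[U]_a$ there are at most $2^{h(b)-h(a)}$ possible values of $[U]_b$.

\step{2}{Windows and the induction hypothesis}
Mark the grid points $r\in[0,n]$ at which $h(r)-\Lambda r$ is no larger than at any earlier grid point. The last marked point is at least $n-h(n)/\Lambda\ge(1-2/M)n$. A \emph{window} is an interval $W=[a,b)$ between consecutive marked points. Write $|W|=b-a$ and $h(W)=h(b)-h(a)$. Then
\begin{equation}\label{eq.kt}
h(b)-h(r)\le\Lambda(b-r)\quad\text{for all grid points }r\in[0,b].
\end{equation}
Call $W$ \emph{long} if $|W|>m$. In this case $b-m$ is not marked, so
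\begin{equation}\label{eq.long}
h(W)\ge\Lambda(|W|-m)\ge\Lambda|W|/2.
\end{equation}
In particular all windows have length at most $4n/M$. From now on we use only the windows with $a<(1-\eta)n$. For large $M$ they cover $[0,(1-\eta)n)$ and lie in $[0,(1-\eta/2)n]$.

Condition on $[U]_a$ and rescale by $2^a$. Since $h(W)\le\Lambda|W|$ and $|W|\ge m$, the induction hypothesis gives
\[
\int H\big([U]_{b-\theta^2|W|}\,\big|\,[U]_a,[p_{\le j}]_b\big)\,d\nu\le\theta^2\Lambda|W|+O(1).
\]
If $|W|\le m/\theta$, then $H([U]_b|[U]_{b-\theta^2|W|})$ is at most the term $r=b$ of $\cE$. Otherwise \eqref{eq.kt} bounds it by $\Lambda(\theta^2|W|+m)\le2\theta\Lambda|W|$. As $3\theta\Lambda\le\eta\lambda/8$, we obtain
\begin{equation}\label{eq.ind}
\sum_W\int H\big([U]_b\,\big|\,[U]_a,[p_{\le j}]_b\big)\,d\nu\le\cE+\tfrac18\eta\lambda n+O(n/m).
\end{equation}

\step{3}{Weights on the set of scales}
For $y\in J$, a window $W=[a,b)$ and a grid point $t\in W$, let $\cG_t$ be the partition generated by
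\[
[U]_a,\qquad[p_{\le k-1}]_a,\qquad[p_{<j}]_n,\qquad[p_j]_t.
\]
Define
\[
\tau(W)=\int H\big([U]_b\,\big|\,[U]_a,[p_{<j}]_n\big)\,d\nu,\qquad\xi(W)=\int H\big([p_j]_b\,\big|\,\cG_a\big)\,d\nu.
\]
Up to errors $O(1)$, the difference $\tau(W)-\xi(W)$ is nonnegative and at most the term of $W$ in \eqref{eq.ind}. By the chain rule, $\sum\tau(W)$ is at least the left side of \eqref{eq.start}. Hence $\sum\xi(W)\ge\eta\lambda n/2$. Call $W$ \emph{active} if $\xi(W)\ge\eta h(W)/8$. The active windows contribute at least $\eta\lambda n/4$ to the last sum. For a long active window we have $h(W)\ge\Lambda m$, and so
\begin{equation}\label{eq.active}
\tau(W)\ge\eta h(W)/10.
\end{equation}

For a grid point $t$ in an active window $W$, let $m\omega_t$ be the entropy of $[p_j]_{t+m}$ on the atom of $\cG_t$ containing $U$. Thus $\omega_t\in[0,1]$ is a function of $(y,U)$. Put $\omega_t=0$ for other $t$. By the chain rule, the conditional expectation of $\sum_{t\le t'<b}m\omega_{t'}$ given $\cG_t$ is the entropy of $[p_j]_b$ on the atom. This is at most $h^*(W):=h(W)+O(1)$.

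In each window, once the running sum of the $m\omega_t$ has reached $h^*(W)$, we reset all later $\omega_t$ to zero. The expected amount removed is at most $h^*(W)$ times the probability of stopping, and hence at most the expected amount retained. With
\[
N=\lambda n/m,
\]
the truncated weights therefore satisfy
\begin{equation}\label{eq.weights}
\sum_{t\in W}\omega_t\le\frac{2h^*(W)}m,\qquad\sum_t\omega_t\le5N,\qquad\int\E\sum_t\omega_t\,d\nu\ge\frac{\eta N}8.
\end{equation}
If $t$ lies in a window which is not long, then $\omega_t\le h^*(W)/m\le2\Lambda$.

\step{4}{A binary tree of directions}
By \eqref{eq.weights}, the set $Y_0$ of $y\in\spt\nu$ with $\E\sum_t\omega_t\ge\eta N/16$ has measure at least $\eta/80$. Let $\ell$ be the largest grid point not exceeding $\eta n/(4k)$. By \eqref{eq.nu}, $\log|Y_0|_\ell\ge\lambda\ell/K-O(1)$.

Consider the tree of dyadic intervals meeting $Y_0$ whose levels are the grid points in $[0,\ell]$. Pigeonhole the number of children, from the bottom up, at a cost of a factor $O(m)$ per level. This gives a subtree with one root and at least $2^{3\lambda\ell/(4K)}$ leaves, in which the number of children of a vertex depends only on its level. The levels less than $\ell/(4K)$ account for a factor of at most $2^{\lambda\ell/(4K)+O(m)}$, by \eqref{eq.nu}. The levels with at most two children account for at most $2^{\ell/m}$, and every other level for at most $2^m$. So there is a set $R\subset[\ell/(4K),\ell)$ of grid points, with
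\[
cN\le\#R\le N,
\]
at which the vertices have at least three children.

Keep two nonadjacent children at the levels in $R$ and one child at the other levels, and choose a point of $Y_0$ in each leaf. This gives a set $Y\subset Y_0$ indexed by $\{0,1\}^R$. For $\rho\in R$, changing the coordinate $\rho$ is an involution $y\mapsto y^\rho$ of $Y$, with
\begin{equation}\label{eq.flip}
2^{-\rho-m}\le|y^\rho-y|\le2^{-\rho}.
\end{equation}
For large $M$, every $\rho\in R$ is at least twice the length of every window.

\step{5}{Comparing nearby directions}
For integers $r$ and $\rho\ge0$, let $\cB(y,r,\rho)$ be the partition generated by $[p_i(y)]_{r-i\rho}$, $0\le i<k$. It becomes finer as $\rho$ decreases. If $u$ is the difference of two values of $U$ on one atom, then $|u|=O(2^{-r+(k-1)\rho})$. For $|y'-y|\le2^{-\rho}$ and $0\le i<k$, Taylor's formula then gives
\begin{equation}\label{eq.taylor}
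\langle u,\gamma^{(i)}(y')\rangle=O(2^{-r+i\rho}),\qquad\langle u,\gamma(y')-\gamma(y)\rangle=O(2^{-r+\rho}|y'-y|).
\end{equation}

Fix $r_0\in L\Z\cap[0,n]$. Choose $y\in Y$ and $\rho\in R$ uniformly, and then an atom of $\cB=\cB(y,r_0,\rho)$ according to its probability. Let $\alpha$ and $\beta$ be the laws, on this atom, of $p_0=p_0(y)$ and of
\[
w=p_0(y^\rho)-p_0(y).
\]
Both are supported on intervals of length $O(2^{-r_0})$. We claim that
\begin{equation}\label{eq.nogain}
\text{the average of }H_{r_0+L}(\alpha*\beta)-H_{r_0+L}(\alpha)\text{ is at most }O(1).
\end{equation}

By \eqref{eq.taylor}, each atom of $\cB$ meets $O(1)$ atoms of $\cB(y^\rho,r_0,\rho)$. Hence
\[
H\big([p_0+w]_{r_0+L}\,\big|\,\cB\big)\le H\big([p_0(y^\rho)]_{r_0+L}\,\big|\,\cB(y^\rho,r_0,\rho)\big)+O(1).
\]
Since $y\mapsto y^\rho$ permutes $Y$, the last entropy has the same average as $H([p_0]_{r_0+L}|\cB)$. To prove \eqref{eq.nogain}, it remains to replace $p_0+w$ by an independent sum.

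Let $\cB'=\cB(y,r_0,\rho-L)$. By \eqref{eq.taylor} there is a $\cB'$-measurable $\tilde w$ with $w-\tilde w=O(2^{-r_0-L})$. The mutual information of $[p_0]_{r_0+L}$ and $[\tilde w]_{r_0+L}$ given $\cB$ is at most
\[
H\big([p_0]_{r_0+L}\,\big|\,\cB(y,r_0,\rho)\big)-H\big([p_0]_{r_0+L}\,\big|\,\cB(y,r_0,\rho-L)\big).
\]
The first entropy is monotone in $\rho$ and lies in $[0,L]$. So the sum of these differences over $\rho\in R$ is at most $L^2$, and their average tends to $0$ as $n\to\infty$. By Pinsker's inequality, the average total variation distance between the joint law of the two variables on an atom and the product of its marginals also tends to $0$. They take $O(2^L)$ values on each atom, so uniform continuity of entropy gives \eqref{eq.nogain} for large $n$.

Call a grid point $r\in[r_0,r_0+L)$ \emph{full} for the atom if $H_{r+km}(\alpha)-H_r(\alpha)\ge km-m^{-2}$. Call it \emph{empty} if $H_{r+km}(\beta)-H_r(\beta)\le m^{-2}$. Let $\delta$ be given by Theorem \ref{thm.hoch} with $q=km$ and $\e=m^{-2}$. The quantity in \eqref{eq.nogain} is always at least $-O(1)$. By Markov's inequality it exceeds $\delta L$ with probability $O(1/(\delta L))$, which is at most $1/m$ for large $L$. Summing over $r_0$, we find that
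\begin{equation}\label{eq.neither}
\text{on average, }O(n/m^2)\text{ grid points in }[0,n]\text{ are neither full nor empty.}
\end{equation}

\step{6}{A sumset of scales}
Fix $y\in Y$. For a grid point $r\in[0,n)$ write $r_0=L\lfloor r/L\rfloor$. Let $F=F(y,U)$ be the set of $r$ with the following property: for some $\rho\in R$, the entropy of $[p_0]_{r+m}$ is at least $m/2$ on the atom of $[p_0]_r\vee\cB(y,r_0,\rho)$ containing $U$.

For fixed $r$ these partitions are nested. Stopping at the largest such $\rho$, and using that conditioning reduces entropy, gives
\[
\tfrac m2\,\mathbb P(r\in F)\le H([p_0]_{r+m}|[p_0]_r).
\]
Since $H_n(p_0)\le h(n)+O(1)$, it follows that
\begin{equation}\label{eq.F}
\E\,\#F\le5N.
\end{equation}

Now let $t$ be a grid point in an active window $W=[a,b)$, let $\rho\in R$, and put $r=t+j\rho$. Then $r+km\le n$. Consider an atom of $\cB=\cB(y,r_0,\rho)$. If $r$ is full for it, then $H_{r+m}(\alpha)-H_r(\alpha)\ge m-m^{-2}$. So $r\in F$ with conditional probability at least $1-2m^{-3}$.

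Suppose instead that $r$ is empty. The partition $\cG_t$ refines $\cB$, because $r_0-i\rho$ is at most $n$ for $i<j$, at most $t$ for $i=j$, and at most $t-\rho\le a$ for $i>j$. If $u$ is the difference of two values of $U$ on an atom of $\cG_t$, then $|u|=O(2^{-a})$ and $|\langle u,\gamma^{(i)}(y)\rangle|\le2^{-n}$ for $i<j$. Hence
\[
\langle u,\gamma(y^\rho)-\gamma(y)\rangle=\frac{(y^\rho-y)^j}{j!}\langle u,\gamma^{(j)}(y)\rangle+O\big(2^{-n}+2^{-a-(j+1)\rho}\big).
\]
The error is $O(2^{-r-km})$, since $\rho\ge|W|+km$. By \eqref{eq.flip}, on this atom of $\cG_t$ the variable $w$ varies by $O(2^{-r})$, and $[w]_{r+km}$ determines $p_j$ to within $O(2^{-t-m})$. So $m\omega_t$ is at most $O(1)$ plus the entropy of $[w]_{r+km}$ given $[w]_r$ on this atom. Averaging over the atoms of $\cG_t$ inside our atom of $\cB$, we see that $\omega_t$ has conditional expectation $O(1/m)$.

In both cases $\omega_t1_{r\notin F}$ has conditional expectation $O(1/m)$. Put
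\[
\psi(t)=\frac1{\#R}\sum_{\rho\in R}1_F(t+j\rho).
\]
By \eqref{eq.neither}, the average over $y\in Y$ of $\E\sum_t\omega_t(1-\psi(t))$ is $O(n/m^2)=O(N/m)$. Since $Y\subset Y_0$, the average of $\E\sum_t\omega_t\psi(t)$ is at least $\eta N/20$. By \eqref{eq.F} there is an outcome $(y,U)$ for which
\begin{equation}\label{eq.outcome}
\sum_t\omega_t\psi(t)\ge\frac\eta{40}N+\frac\eta{200}\#F.
\end{equation}

\step{7}{Clusters of windows}
We use this outcome only to select some windows. By \eqref{eq.weights} and \eqref{eq.outcome}, $\#F\le CN$. Let
\[
S=\{t:\omega_t\ge c_1\text{ and }\psi(t)\ge c_1\}.
\]
Since $\sum\psi(t)\le\#F$ and $\sum\omega_t\le5N$, for small enough $c_1$ the points outside $S$ contribute at most $\eta N/80$ to \eqref{eq.outcome}. Hence $cN\le\#S\le CN$, and at least $cN^2$ pairs $(t,\rho)\in S\times R$ satisfy $t+j\rho\in F$. Lemma \ref{lem.bsg} gives $S'\subset S$ with $\#S'\ge cN$ and $\#(S'-S')\le C\#S'$. Let $G\le n$ and $M_1$ be given by Lemma \ref{lem.gap} for $S'$ and $T$. Note that $M_1$ does not depend on $M$.

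Because $c_1>2\Lambda$, each point of $S'$ lies in a long active window. For such a window, \eqref{eq.weights} gives $\#(S'\cap W)\le Ch(W)/m$. Let $\cW$ be the set of long active windows with $\#(S'\cap W)\ge c_2h(W)/m$. As $\sum h(W)/m\le2N$, for small $c_2$ these contain half of $S'$. So $\sum_{\cW}h(W)\ge c\lambda n$, and \eqref{eq.active} gives
\begin{equation}\label{eq.mass}
\sum_{W\in\cW}\tau(W)\ge c\lambda n.
\end{equation}

If $W\in\cW$ had length at least $G/T$, then \eqref{eq.long} and Lemma \ref{lem.gap}(b) would give
\[
\frac{c_2M\lambda|W|}{2m}\le\#(S'\cap W)\le\frac{CM_1\lambda|W|}m.
\]
We choose $M$ so large that this is impossible. Thus $m<|W|<G/T$ for all $W\in\cW$.

By Lemma \ref{lem.gap}(a), $S'$ splits into clusters of diameter at most $G/T$, at distance more than $G$ from one another. Each $W\in\cW$ meets one cluster. So the windows in $\cW$ are contained in intervals $[a,a+D]$, where $D=3G/T$ and $a$ runs over a $G/2$-separated set $\mathcal A$ of left endpoints of windows. By the chain rule and \eqref{eq.mass},
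\begin{equation}\label{eq.blocks}
\sum_{a\in\mathcal A}\tau_a\ge c\lambda n,\qquad\text{where }\tau_a=\int H\big([U]_{a+D}\,\big|\,[U]_a,[p_0]_n\big)\,d\nu.
\end{equation}

\step{8}{Filling the gaps}
Put $P(r)=\int H_r(p_0(y))\,d\nu(y)$ and $\kappa=4kK$. We claim that if $a\in\mathcal A$, $\rho\ge D$ and $\kappa\rho\le\eta G/2$, then
\begin{equation}\label{eq.zone}
\tau_a\le k\big(P(a+\kappa\rho)-P(a+\rho)\big)+O(1).
\end{equation}
Note that $a+\kappa\rho\le n$. Choose a dyadic interval of level $\rho$ according to $\nu$, and then choose $y_1,\dots,y_k$ independently from the normalised restriction of $\nu$ to it. Each $y_i$ has law $\nu$. By \eqref{eq.nu}, two of these points lie within $2^{-3K\rho}$ of each other with probability $O(2^{\lambda\rho}2^{-3\lambda\rho})$. If we write $\tau_a$ as an average over $y_1$, this event contributes $O(D2^{-2\lambda\rho})=O(1)$.

Outside this event, consider the divided differences of $\gamma$ at $y_1,\dots,y_{i+1}$, for $0\le i<k$. They equal $\gamma^{(i)}(y_1)/i!+O(2^{-\rho})$. Since $\rho\ge m$ is large, they form a basis whose inverse matrix has norm $O(1)$. It follows that
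\[
|u|\le O(2^{3kK\rho})\max_i|\langle u,\gamma(y_i)\rangle|\qquad(u\in\R^k).
\]
So the intervals $[p_0(y_i)]_{a+\kappa\rho}$ together determine $U$ to within $O(2^{-a-D})$. On the other hand, $[U]_a$ and $[p_0(y_1)]_n$ determine each $p_0(y_i)$ to within $O(2^{-a-\rho})$. Therefore
\[
H\big([U]_{a+D}\,\big|\,[U]_a,[p_0(y_1)]_n\big)\le\sum_{i=1}^kH\big([p_0(y_i)]_{a+\kappa\rho}\,\big|\,[p_0(y_i)]_{a+\rho}\big)+O(1),
\]
and averaging proves \eqref{eq.zone}.

Apply \eqref{eq.zone} with $\rho=D\kappa^i$ for $0\le i<I$, where $I=\lfloor\log_\kappa(\eta T/6)\rfloor$. As $i$ and $a\in\mathcal A$ vary, the intervals $[a+\rho,a+\kappa\rho)$ are disjoint subsets of $[0,n]$. Also $\#\mathcal A\le n/m$ and $P(n)\le2\lambda n+O(1)$. Summing and using \eqref{eq.blocks}, we get
\[
Ic\lambda n\le kP(n)+O(In/m)\le3k\lambda n.
\]
The constant $c$ does not depend on $T$. So this is false if $T$ was chosen large enough, and the induction is complete.
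\end{proof}

\begin{remark}
The covering bound in \eqref{eq.nu} is essential in Step 8. Together with the Frostman bound, it forces $\nu$ to separate points somewhere in every range of levels $[\rho,3K\rho]$. A long gap in the set of scales contains many such ranges, and each receives its own copy of the entropy lost by the projection. The sets in Theorem \ref{thm.ex} escape this mechanism because they branch only in very sparse ranges of levels. Such sets have large upper box dimension, which is why they do not conflict with Theorem \ref{thm.main}.
\end{remark}

\begin{thebibliography}{CSWZ26}

\bibitem[Ban93]{Ba} W. Banaszczyk, \emph{New bounds in some transference theorems in the geometry of numbers}, Math. Ann. 296 (1993), 625--635.

\bibitem[Bou10]{Bo} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010), 193--236.

\bibitem[CO26]{CO} A. Cushman and W. O'Regan, \emph{A note on the sum-product problem for fractal sets}, arXiv:2604.21949.

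\bibitem[CSWZ26]{CSWZ} A. Cohen, P. Shmerkin, H. Wang and D. Zakharov, \emph{Spread-out Furstenberg sets II: general configurations and fractal restricted projections}, arXiv:2610.13682.

\bibitem[DO26]{DO} C. Demeter and W. O'Regan, \emph{New discretised polynomial expander and incidence estimates}, arXiv:2601.01264.

\bibitem[ER00]{ER} G. Elekes and L. R\'onyai, \emph{A combinatorial problem on polynomials and rational functions}, J. Combin. Theory Ser. A 89 (2000), 1--20.

\bibitem[Fal03]{Fa} K. Falconer, \emph{Fractal Geometry}, 2nd ed., Wiley, 2003.

\bibitem[Hoc14]{Ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014), 773--822.

\bibitem[HS12]{HS} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012), 1001--1059.

\bibitem[KM75]{KM} R. Kaufman and P. Mattila, \emph{Hausdorff dimension and exceptional sets of linear transformations}, Ann. Acad. Sci. Fenn. Ser. A I Math. 1 (1975), 387--392.

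\bibitem[KV83]{KV} V. Kaimanovich and A. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.

\bibitem[LPPS26]{LPPS} J. Li, M.-Q. Pham, T. Pham and C.-Y. Shen, \emph{Explicit dimension expansion for analytic maps and spectral averaging for Jacobi operators with singular site laws}, arXiv:2611.41745.

\bibitem[LPZ26]{LPZ} S. Lee, C. Pohoata and D. G. Zhu, \emph{The Minkowski grid has robustly many repeated distances}, arXiv:2607.05374.

\bibitem[Orp24]{Or} T. Orponen, \emph{On the projections of Ahlfors regular sets in the plane}, arXiv:2410.06872.

\bibitem[OS26]{OS} T. Orponen and P. Shmerkin, \emph{Spread-out Furstenberg sets I: the sticky case}, arXiv:2610.13677.

\bibitem[Poh26]{Po} C. Pohoata, \emph{Split primes and the Elekes--R\'onyai problem}, arXiv:2606.13619.

\bibitem[Ros57]{Ro} M. Rosenlicht, \emph{Some rationality questions on algebraic groups}, Ann. Mat. Pura Appl. 43 (1957), 25--50.

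\bibitem[RSS16]{RSS} O. Raz, M. Sharir and J. Solymosi, \emph{Polynomials vanishing on grids: the Elekes--R\'onyai problem revisited}, Amer. J. Math. 138 (2016), 1029--1065.

\bibitem[RW23]{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem[RZ24]{RZ} O. Raz and J. Zahl, \emph{On the dimension of exceptional parameters for nonlinear projections, and the discretized Elekes--R\'onyai theorem}, Geom. Funct. Anal. 34 (2024), 209--262.

\bibitem[SZ24]{SZ} J. Solymosi and J. Zahl, \emph{Improved Elekes--Szab\'o type estimates using proximity}, J. Combin. Theory Ser. A 201 (2024), 105813.

\bibitem[TV06]{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem[Wu25]{Wu} M. Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv:2503.21923.

\end{thebibliography}
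\end{document}
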